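\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\BB}{{\mathbf B}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Toral endomorphisms and generic lattice orbits]{Toral endomorphisms and generic orbits in the space of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an ergodic measure for an endomorphism of the $d$-torus that has positive entropy on all algebraic factors. We show that almost every point determines a lattice whose orbit under the diagonal flow is equidistributed in the space of lattices. In particular, for every ergodic $\times p$-invariant measure of positive entropy, almost every number is normal for the Gauss map. We deduce that, for every toral endomorphism in every dimension, the points with nondense orbit on the torus and equidistributed orbit in the space of lattices form a set of full Hausdorff dimension. Shi and Tseng obtained density, for the $\times p$-map and for hyperbolic automorphisms of the $2$-torus.
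\end{abstract}

\maketitle

\section{Introduction}

Given two dynamical systems, how many points have a nondense orbit for the first and a dense orbit for the second? Bergelson, Einsiedler and Tseng \cite{BET} studied this question for commuting algebraic maps of compact spaces. Shi and Tseng \cite{ST} took the first system to be the $\times p$-map of the circle or a hyperbolic automorphism of the $2$-torus, and the second to be a diagonal flow on the space of lattices. Using invariant measures of nearly maximal entropy, they showed that such points form a set of full Hausdorff dimension.

In this paper we prove the pointwise theorem behind their result. Density is replaced by equidistribution, nearly maximal entropy by positive entropy, and the two maps by an arbitrary endomorphism of a torus of any dimension. The result is an analogue, for the space of lattices, of Host's theorem on normal numbers \cite{Host}.

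\subsection{Statement of results}
Let $d\ge1$ and $n=d+1$. Let $X=\SL_n(\RR)/\SL_n(\ZZ)$ be the space of unimodular lattices in $\RR^n$, with Haar probability measure $\mu_X$. For $s\in\RR^d$ and $t\in\RR$, put
\[
u(s)=\begin{pmatrix}1_d&s\\0&1\end{pmatrix},\qquad h(s)=u(s)\ZZ^n,\qquad
a_t=\begin{pmatrix}e^{t/n}1_d&0\\0&e^{-dt/n}\end{pmatrix}.
\]
Thus $a_tu(s)a_{-t}=u(e^ts)$. We call a point $s$ of $\RR^d$, or of $\TT^d=\RR^d/\ZZ^d$, \emph{generic} if
\[
\frac1T\int_0^T f(a_th(s))\,dt\longrightarrow\int f\,d\mu_X\quad\text{for all }f\in C_c(X).
\]
For generic $s$ and any $t_0>0$, the sequence $(a_{kt_0}h(s))_{k\ge0}$ is also equidistributed, and hence dense. Indeed, any limit measure $\mu$ of this sequence satisfies $t_0^{-1}\int_0^{t_0}(a_t)_*\mu\,dt=\mu_X$, and $\mu_X$ is ergodic for $a_{t_0}$.

A nonsingular integer $d\times d$ matrix $A$ induces an endomorphism $T_A$ of $\TT^d$. We say that an ergodic $T_A$-invariant probability measure $\nu$ has \emph{positive entropy on all algebraic factors} if, for every $q\ge1$ and every $T_A^q$-invariant subtorus $Y\ne\TT^d$ (including $Y=\{0\}$), each $T_A^q$-ergodic component of $\nu$ projects to a measure of positive entropy on $\TT^d/Y$. If all powers of $A$ have irreducible characteristic polynomial, this just says that $h_\nu(T_A)>0$.

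\begin{thm}\label{thm1}
Let $\nu$ be an ergodic $T_A$-invariant probability measure on $\TT^d$ with positive entropy on all algebraic factors. Then $\nu$-almost every $x$ is generic. More generally, for each fixed $b_0\in\RR^d$, the point $x+b_0$ is generic for $\nu$-almost every $x$.
\end{thm}

The matrix $A$ need not be hyperbolic, irreducible or semisimple. The hypothesis on $\nu$ cannot be omitted, nor weakened in general to $h_\nu(T_A)>0$, because rational points and points of proper subtori have divergent orbits in $X$.

\begin{coro}\label{cor1}
Let $T$ be the $\times p$-map on $\TT$, $p\ge2$, or a hyperbolic automorphism of $\TT^2$.
\begin{enumerate}
\item If $\nu$ is $T$-invariant and ergodic with positive entropy, then $\nu$-almost every point is generic. On $\TT$, the orbit of $\nu$-almost every point under the Gauss map is equidistributed for the Gauss measure.
\item For every closed set $F$ with $TF=F$, the generic points of $F$ form a set of the same Hausdorff dimension as $F$.
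\end{enumerate}
\end{coro}

\begin{proof}
Part (1) follows from Theorem~\ref{thm1} and the fact that generic numbers equidistribute under the Gauss map \cite[\S13]{SW}. For (2), let $c=1/\log p$ on $\TT$, and let $c=2/\log|\lambda|$ on $\TT^2$, where $\lambda$ is the expanding eigenvalue. Covering by Bowen balls gives $\dim F\le c\,h_{top}(T|_F)$. An ergodic measure $\nu$ has dimension $c\,h_\nu(T)$ by \cite{BK,Y}. Now apply the variational principle and (1).
\end{proof}

\begin{thm}\label{thm2}
Let $T_A$ be any endomorphism of $\TT^d$ as above, and let $\mathcal S\subset\TT^d$ be finite. The set of generic points whose forward orbit closure under $T_A$ misses $\mathcal S$ has Hausdorff dimension $d$. If $T_A$ is an automorphism, the same holds for two-sided orbits.
\end{thm}

Theorem~\ref{thm2} contains the two main theorems of \cite{ST}.

\begin{rema}
Two earlier results concern general measures of positive entropy. Einsiedler, Fishman and Shapira \cite{EFS} proved almost sure \emph{density} for the $\times p$-map. Shi \cite{Shi} proved, for the two maps in Corollary~\ref{cor1}, that limits of the \emph{averaged} measures $\frac1T\int_0^T(a_t)_*h_*\nu\,dt$ are multiples of $\mu_X$.

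Hochman and Shmerkin \cite{HS} asked about Gauss normality in the middle-third Cantor set. Simmons and Weiss \cite{SW} answered this by proving almost sure genericity for self-similar measures, which also gives Theorem~\ref{thm2} for $d=1$. Their theorem was extended to Markov measures in \cite{PS}, and to sponges, with the flow adapted to the sponge, in \cite{PSS}. For translates of self-similar and product-type self-affine measures, see \cite{BHZ,KLW,Z}. All of these works use independent or Markovian digits, whereas the digits here form an arbitrary ergodic process. Genericity for Lebesgue measure on affine subspaces is treated by Shah and Yang \cite{SY}.
\end{rema}

\subsection{Ideas in the proof}
We do not use the higher rank measure rigidity on which \cite{EFS,Shi,ST} rest. We record the digits of a typical point together with its orbit in $X$ and pass to a limit measure, using martingales as in \cite{HS}.

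The main step is to show that the orbit has positive entropy relative to the digits. The past of a stationary process carries only $o(L)$ information about its next $L$ digits. So if the digits determined the orbit, then by trying several independent futures we would find that a suitable coordinate of the lattice has dimension zero. A closing lemma rules this out. (Projections along varying futures also drive the method of B\'enard and He \cite{BH}.)

Positive relative entropy gives unipotent invariance. The argument is a version of the exponential drift of Benoist and Quint \cite{BQ}, arranged as in Eskin and Lindenstrauss \cite{EsL}, combined with the commutator idea of Einsiedler and Katok \cite{EK}. Ratner's theorem then applies.

We must also exclude escape of mass and certain closed orbits attached to number fields. The difficulty is that, at small scales, $\nu$ may look like a measure on a proper affine subspace. We combine ideas from \cite{EMM,KM} with an auxiliary diagonal flow, a device that also appears in \cite{SY}.

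\section{Proof of Theorem~\ref{thm1}}\label{sec2}

We deduce Theorem~\ref{thm1} from a statement about random series. The proofs of four propositions are deferred to Sections~\ref{sec4}--\ref{sec7}.

Let $\PP$ be an ergodic probability measure for the shift $\sigma$ on the space $\Omega$ of two-sided sequences in a finite alphabet, and let $h(\PP)$ be its entropy. Write $\omega^-=(\omega_k)_{k<0}$ and $\omega^+=(\omega_k)_{k\ge0}$. Let $E\subset\RR^d$ be a nonzero subspace, let $M\in\operatorname{GL}(E)$ have spectral radius $e^{-\chi}<1$, and let $D$ be a map from the alphabet to $E$. Put
\[
y_k=\sum_{i\ge0}M^iD(\omega_{k+i}).
\]
On a probability space carrying $\omega$, we call a $\sigma$-algebra $\F_0$ a \emph{past} if $\omega^-$ is $\F_0$-measurable and $\F_0$ is conditionally independent of $\omega^+$ given $\omega^-$.

\begin{thm}\label{thm3}
Suppose that
\begin{itemize}
\item[(D)] $\|\xi|_E\|\gg\|\xi\|^{1-d}$ for all nonzero integer linear forms $\xi$ on $\RR^d$;
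\item[(N)] almost surely, the law of $y_0$ given $\omega^-$ gives zero mass to every proper affine subspace of $E$.
\end{itemize}
If $\F_0$ is a past and $b\in\RR^d$ is $\F_0$-measurable, then $s=b+y_0$ is almost surely generic.
\end{thm}

\begin{prop}\label{pCode}
In the setting of Theorem~\ref{thm1} there is $q\ge1$ such that each $T_A^q$-ergodic component of $\nu$ is the law, modulo $\ZZ^d$, of a point $b+y_0$ as in Theorem~\ref{thm3}.
\end{prop}

Since $b$ may be replaced by $b+b_0$, these two statements imply Theorem~\ref{thm1}. We turn to Theorem~\ref{thm3}.

Write $\RR^n=\RR^d\oplus\RR\mathbf e$, where $\mathbf e$ is the last basis vector. Choose a Euclidean structure in which $\mathbf e$ is a unit vector orthogonal to $\RR^d$, the lattice $\ZZ^n$ has covolume one, $\|M\|<1$, and the semisimple part of $M$ is normal. Put $t_k=-\log\|M^k\|$. By the Jordan form, $t_k=\chi k-m_0\log(1+k)+O(1)$ for some $m_0\ge0$. Taking the leading term of $M^k$, we also obtain a nonzero $M$-invariant subspace $V$, on which $M=e^{-\chi}R$ with $R$ orthogonal, and a linear surjection $\pi:E\to V$ commuting with $M$, such that
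\begin{equation}\label{eqJordan}
e^{t_k}M^k-R^k\pi\to0,\qquad t_{k+1}-t_k\to\chi .
\end{equation}
Extend $R$ to $\RR^n$ by the identity on $V^\perp$, and let $\mathcal R$ be the compact group it generates. Put
\[
\F_k=\F_0\vee\sigma(\omega_0,\dots,\omega_{k-1}),\qquad s_k=s-M^ky_k .
\]
The point $s_k$ is $\F_k$-measurable.

Let $\Sing\subset X$ be the set of lattices $\Lambda$ for which there is a matrix $B$ that commutes with all $a_t$, satisfies $B\Lambda\subset\Lambda$, and has minimal polynomial irreducible over $\QQ$ of degree at least two.

\begin{prop}\label{pAvoid}
Almost surely, every weak-$*$ limit of $\frac1T\sum_{k<T}\delta_{a_{t_k}h(s)}$ is a probability measure giving zero mass to $\Sing$.
\end{prop}

Let $a=a_\chi$. On $\Omega\times\mathcal R\times X$ define
\[
\Phi(\omega,\rho,W)=(\sigma\omega,\rho R,aW),\qquad Y=\pi y_0(\omega),\qquad Z=u(-\rho Y)W .
\]
A $\Phi$-invariant probability measure is \emph{adapted} if its $\Omega$-marginal is $\PP$ and $\G=\sigma(\omega^-,\rho,Z)$ is a past.

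\begin{lem}\label{lAdapt}
Almost surely, every weak-$*$ limit of $\frac1T\sum_{k<T}\delta_{(\sigma^k\omega,R^k,a_{t_k}h(s))}$ is adapted. Almost every ergodic component of an adapted measure is adapted.
\end{lem}

\begin{proof}
A limit $\mu$ is a probability measure by Proposition~\ref{pAvoid}, is $\Phi$-invariant by \eqref{eqJordan}, and has marginal $\PP$ by the ergodic theorem. By \eqref{eqJordan}, the value of $Z$ at the $k$-th point is $u(o(1))Z_k$, where $Z_k=a_{t_k}h(s_k)$ is $\F_k$-measurable.

Let $f(\omega^-,\rho,Z)$ be continuous with compact support, let $\psi$ be a function of $\omega_0,\dots,\omega_{L-1}$, and let $\bar\psi=\mathbf E(\psi\mid\omega^-)$. Along each residue class modulo $L$, the terms
\[
f\big((\sigma^k\omega)^-,R^k,Z_k\big)\,(\psi-\bar\psi)(\sigma^k\omega)
\]
are bounded martingale differences, so their averages tend to zero almost surely. Approximate $\bar\psi$ in $L^1(\PP)$ by continuous functions, and control the error along the orbit by the ergodic theorem. This gives $\int f\cdot(\psi-\bar\psi)\,d\mu=0$. Countably many pairs $f,\psi$ suffice to conclude that $\mu$ is adapted.

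The $\sigma$-algebras $\Phi^{-k}\G$ increase to the Borel $\sigma$-algebra. Hence invariant sets belong to $\G$ modulo null sets, and conditioning on them preserves the conditional independence. The marginal $\PP$ is preserved because it is ergodic.
\end{proof}

\begin{prop}\label{pEnt}
Every ergodic adapted measure $\mu$ satisfies $h_\mu(\Phi)>h(\PP)$.
\end{prop}

\begin{prop}\label{pRigid}
If $\mu$ is ergodic and adapted and $h_\mu(\Phi)>h(\PP)$, then its $X$-marginal either equals $\mu_X$ or is carried by $\Sing$.
\end{prop}

\subsection{Finishing the proof of Theorems~\ref{thm1} and~\ref{thm3}}
Every limit in Proposition~\ref{pAvoid} is the $X$-marginal of a limit in Lemma~\ref{lAdapt}. Almost every ergodic component of the latter is adapted and gives no mass to $\Sing$. By Propositions~\ref{pEnt} and~\ref{pRigid}, such a component has $X$-marginal $\mu_X$. So $(a_{t_k}h(s))$ is almost surely equidistributed. Applying this to the functions $\int_0^\chi f\circ a_t\,dt$, and using $t_{k+1}-t_k\to\chi$, we see that $s$ is generic. \qed

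\section{Proof of Theorem~\ref{thm2}}

Suppose first that some eigenvalue of $A$ is a root of unity. Then $\xi A^q=\xi$ for some $q\geq1$ and some nonzero integer form $\xi$. On the orbit closure of $x$, the character $\xi$ takes only the values $\xi A^ix$, $0\le i<q$. So for Lebesgue almost every $x$ this closure misses $\mathcal S$. Almost every $x$ is also generic, by Theorem~\ref{thm1} for the doubling map of $\TT^d$.

Otherwise, by Kronecker's theorem, every irreducible factor of the characteristic polynomial has a root outside the unit circle. Let $\chi_0>0$ be smaller than $|\log|z||$ for every eigenvalue $z$ with $|z|\ne1$, and let $0<\eps<\chi_0$. Choose a quotient torus $\varpi:\TT^d\to\TT^{d'}$, $d'\ge1$, on which the induced matrix $A'$ is irreducible over $\QQ$, and hence semisimple.

By \cite{BFK}, the points whose forward $T_{A'}$-orbit closure misses $\varpi(\mathcal S)$ form a winning set, which has dimension $d'$. This set is a countable union of closed forward invariant sets $F$ missing $\varpi(\mathcal S)$. Let $e^{\chi_1}$ be the spectral radius of $A'$. Covering Bowen balls of length $k$ by balls of radius $e^{-\chi_1k}$ gives, as in \cite[Proposition~2.4]{BET},
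\[
h_{top}(T_{A'})-h_{top}(T_{A'}|_F)\le\chi_1(d'-\dim F).
\]
Take a measure of nearly maximal entropy on a suitable $F$, lift it by Haar measure on the fibres of $\varpi$, and pass to an ergodic component. We obtain an ergodic $\nu$ with $h_\nu(T_A)>h_{top}(T_A)-\eps$ and $\varpi(\operatorname{supp}\nu)\cap\varpi(\mathcal S)=\emptyset$. The difference between topological and measure entropy does not increase on passing to a quotient torus, and every nontrivial algebraic factor of $T_A^q$ has topological entropy greater than $q\chi_0$. So Theorem~\ref{thm1} applies to $\nu$.

For forward orbits, let $\iota=1$ and let $E^\sharp$ be the unstable subspace of $A$. For two-sided orbits, let $\iota=2$ and let $E^\sharp$ be the sum of the stable and unstable subspaces. Let $x$ have law $\nu$, and let $b$ be independent of $x$ and uniform in a small ball of the invariant complement of $E^\sharp$. Since $A'$ is semisimple, the relevant orbit of $\varpi(b)$ stays near $0$. So the orbit closure of $x+b$ misses $\mathcal S$. By Theorem~\ref{thm1} and Fubini's theorem, $x+b$ is almost surely generic.

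By \cite{BK}, after restricting $\nu$ to a set of positive measure, sets of small diameter in the Bowen metric for the times $0\le i\le k$ (respectively $|i|\le k$) have measure $\ll e^{-\iota k(h_{top}(T_A)-2\eps)}$. The points of $[0,1)^d$ whose $E^\sharp$-component lies in a given ball of radius $e^{-\chi_0k}$ are covered by
\[
O\big(e^{k(\iota h_{top}(T_A)-\chi_0\dim E^\sharp+\eps)}\big)
\]
such sets. Hence the restricted law of $x+b$ gives mass $\ll e^{-k(\chi_0d-5\eps)}$ to every ball of radius $e^{-\chi_0k}$. By the mass distribution principle our set has dimension at least $d-5\eps/\chi_0$. Let $\eps\to0$. \qed

\section{Proof of Proposition~\ref{pAvoid}}\label{sec4}

Let $\BB\subset E$ be a closed ball about $0$, of radius at least $1$, so large that $y_0\in\frac12\BB$ and $D(\omega_0)+M\BB\subset\BB$ for all $\omega$. The sets $Q_k=s_k+M^k\BB$ are nested, $\F_k$-measurable, contain $s$, and have diameter $\ll e^{-t_k}$. For an affine map $\varphi$ from $\RR^d$ to a normed space, put $\|\varphi\|_k=\max_{Q_k}\|\varphi\|$. There is a constant $C_0$ such that
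\begin{equation}\label{eqStep}
\|\varphi\|_{k+1}\le\|\varphi\|_k\le e^{C_0}\|\varphi\|_{k+1}.
\end{equation}
Let $v_k$ be a unit vector along a longest axis of $M^k\BB$. Since $\|M^{k-j}\|\ll e^{-3(t_k-t_j)/4}$, we have
\begin{equation}\label{eqAxis}
\|\varphi\|_j\gg e^{-t_k+3(t_k-t_j)/4}\,\|\partial_{v_k}\varphi\|\qquad(j\le k).
\end{equation}
Let $\eta_\delta(\omega)$ be the supremum, over real affine functions $\varphi$ on $E$, of the probability given $\omega^-$ that $|\varphi(y_0)|<\delta\max_\BB|\varphi|$. By (N) and compactness, $\eta_\delta\to0$ almost surely as $\delta\to0$. For every $\F_k$-measurable affine map $\varphi$,
\begin{equation}\label{eqDecay}
\PP\big(\|\varphi(s)\|<\delta\|\varphi\|_k\ \big|\ \F_k\big)\le\eta_\delta(\sigma^k\omega).
\end{equation}

\subsection{Predictions rarely succeed}
An \emph{$m$-test starting at $j$} is a sequence $(f(i))_{i\ge j}$, with $f(i)$ being $\F_i$-measurable, such that $0\le f(i+1)-f(i)\le C_0$ and
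\[
\PP\big(f(i+m)-f(i)>\sqrt m\ \big|\ \F_i\big)\le d\,\eta_{\exp(-\sqrt m)}(\sigma^i\omega).
\]
By \eqref{eqStep} and \eqref{eqDecay}, an $\F_j$-measurable affine map $\varphi$ defines an $m$-test $f(i)=-\log\|\varphi\|_i$ for every $m$. (We take $f=0$ if $\varphi$ vanishes on $Q_j$.)

\begin{lem}\label{lTest}
For all $c,\eps\in(0,1)$ there are $m,\ell_0\ge1$ and $\alpha>0$ with the following property. Assign to each pair $0\le j<k$ a list of at most $e^{\alpha(k-j)}$ $m$-tests starting at $j$. Call $k$ \emph{caught} if, for some $j\le k-\ell_0$, a test in the list of $(j,k)$ satisfies $f(k)-f(j)\ge c(k-j)$. Then almost surely the caught integers have upper density at most $\eps$, and only finitely many are caught with $j=0$.
\end{lem}

\begin{proof}
Suppose that $f(k)-f(j)\ge c(k-j)$, and call $i\in[j,k)$ a \emph{hit} if $f(i+m)-f(i)>\sqrt m$. We have
\[
\sum_{j\le i<k}\big(f(i+m)-f(i)\big)\ge m\big(c(k-j)-C_0m\big),
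\]
and each term is at most $C_0m$. So if $m$ and then $\ell_0$ are large, there are at least $c_1(k-j)$ hits, where $c_1=c/(2C_0)$.

Choose $p>0$ with $p^{c_1\eps/2}\le1/(2e)$. Call $i$ \emph{rough} if $d\,\eta_{\exp(-\sqrt m)}(\sigma^i\omega)>p$. For large $m$ the rough integers almost surely have density less than $c_1\eps/2$. Put $\alpha=1/(4m)$.

Fix disjoint intervals $[j,k)\subset[0,T)$ of lengths at least $\ell_0$, a test from the list of each, and a residue class modulo $m$. For large $\ell_0$ and $T$ there are at most $me^{2\alpha T}$ such choices. The event that $i$ is a hit and is not rough belongs to $\F_{i+m}$ and has probability at most $p$ given $\F_i$. So the probability of at least $c_1\eps T/(2m)$ such hits in the chosen class is at most
\[
2^{T/m+1}p^{c_1\eps T/(2m)}\le2e^{-T/m}.
\]
By the Borel--Cantelli lemma, almost surely for all large $T$, any disjoint intervals in $[0,T)$ on which catches occur have total length less than $\eps T$. This proves the last assertion. For the density bound, select such intervals greedily, starting from the largest caught $k\le T$.
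\end{proof}

\subsection{No escape of mass}
For a lattice $\Lambda$, let $\dep\Lambda\ge0$ be the maximum of $-\log\operatorname{covol}\Delta$ over the primitive subgroups $\Delta$ of $\Lambda$, including $0$ and $\Lambda$. By Mahler's criterion, $\dep$ is proper on $X$. For a primitive subgroup $\Delta\subset\ZZ^n$ with Pl\"ucker vector $w_\Delta$, and for $g\in\SL_n(\RR)$, the map $\varphi_\Delta(x)=gu(x)w_\Delta$ is affine. Put
\[
\dep(g,k)=\max_\Delta\big(-\log\|\varphi_\Delta\|_k\big),\qquad\theta=\frac1{nd}.
\]

\begin{lem}\label{lDepth}
\textup{(1)} For each $g$ and $m$ there is an $m$-test $f$ with $f(i)=\dep(g,i)+O_m(1)$.

\textup{(2)} For $g=a_\tau$, $\tau\ge0$, and $0\ne\Delta\ne\ZZ^n$, we have $\|\varphi_\Delta\|_0\gg e^{\theta\tau}$.
\end{lem}

\begin{proof}
(1) For $\Delta$ of rank $l$, put $f_\Delta(i)=-\log\|\varphi_\Delta\|_i-Kl(n-l)$, and let $f=\max_\Delta f_\Delta$. Two affine maps on an ellipsoid are simultaneously comparable to their maxima at some point. So, for distinct $\Delta,\Delta'$ of equal rank, submodularity of covolume gives
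\[
f_{\Delta\cap\Delta'}(i)+f_{\Delta''}(i)\ge f_\Delta(i)+f_{\Delta'}(i)+2K-O(1),
\]
where $\Delta''$ is the primitive hull of $\Delta+\Delta'$. If $K$ is large in terms of $m$, it follows that at most one $\Delta$ of each rank has $f_\Delta(i)\ge f(i)-C_0m$. Only these can attain $f(i+m)$. Apply \eqref{eqDecay} to the at most $d$ of them that have rank strictly between $0$ and $n$.

(2) Write $w_\Delta=w_0+w_1\wedge\mathbf e$ with $w_0\in\bigwedge^l\ZZ^d$ and $w_1\in\bigwedge^{l-1}\ZZ^d$. Then
\[
\varphi_\Delta(x)=e^{l\tau/n}(w_0+w_1\wedge x)+e^{-(n-l)\tau/n}w_1\wedge\mathbf e .
\]
The case $w_1=0$ is clear. Otherwise $w_1$ represents a rational subspace of $\RR^d$ of codimension $n-l$. By Minkowski's theorem it is annihilated by a nonzero integer form $\xi$ with $\|\xi\|\ll\|w_1\|^{1/(n-l)}$. By (D), some unit vector $x\in E$ has
\[
\|w_1\wedge x\|\gg\|w_1\|\,\|\xi\|^{-d}\gg\|w_1\|^{-(l-1)/(n-l)}.
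\]
With $z=e^{-(n-l)\tau/n}\|w_1\|$, we get
\[
\|\varphi_\Delta\|_0\gg\max\big(z,\ e^{\tau/n}z^{-(l-1)/(n-l)}\big)\ge e^{(n-l)\theta\tau}.\qedhere
\]
\end{proof}

Given $k$, let $v=v_k$, and let $c_r\in\SL_n(\RR)$ multiply $v$ by $e^{-dr/n}$ and $v^\perp$ by $e^{r/n}$. It commutes with $a_t$, and for $r\ge0$ conjugation by $c_r$ does not expand $u(\RR^d)$. Call $k$ \emph{$(\kappa,N)$-exceptional} if
\[
\dep(a_\tau c_rh(s))\ge N+\kappa(t_k-\tau+r)\quad\text{for some }0\le\tau\le t_k,\ 0\le r\le\theta\tau .
\]

\begin{lem}\label{lExc}
For all $\kappa,\eps>0$ there is $N$ such that, almost surely, the $(\kappa,N)$-exceptional integers have upper density at most $\eps$.
\end{lem}

\begin{proof}
We may assume that $\kappa\le1/(2n)$ and $N\ge1$. Implied constants may depend on $\kappa$. Let $k$ be exceptional, and choose $(\tau,r)$ in the stated range to maximize $\dep(a_\tau c_rh(s))-\kappa(t_k-\tau+r)$. Put
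\[
g=a_\tau c_r,\qquad\ell=\dep(gh(s))\ge N,\qquad q=4n\ell .
\]
Then $t_k-\tau+r\ll\ell$ and $\dep(g,k)\ge\ell-O(1)$.

We claim that $\dep(g,j)\ll1$ for some $j\le k$ with $k-j\ll\ell$. Since $r\le\theta\tau$, Lemma~\ref{lDepth}(2) gives $\dep(g,0)\ll1$. So we may assume that $t_k/\ell$ exceeds a large constant. Then $r+q\le\theta\tau$, and by \eqref{eqAxis} there is $j$ with $k-j\ll\ell$ such that $\|\varphi\|_j\ge e^{-\tau+r+2q}\|\partial_v\varphi\|$ for all affine $\varphi$.

Suppose that $\|\varphi_\Delta\|_j\le1$ for some $\Delta$ of rank $0<l<n$, and write $w=\varphi_\Delta(s)=w_0+w_1\wedge\mathbf e$. Since $\|\partial_v\varphi_\Delta\|=e^{\tau-r}\|w_1\wedge v\|$, we have $\|w\|\le1$ and $\|w_1\wedge v\|\le e^{-2q}$. If $\|w_1\|\le e^{-q}$, then $\|a_{-q}w\|\le2e^{-lq/n}$. Otherwise $v$ is within $e^{-q}$ of the subspace represented by $w$, so $\|w\wedge v\|\le e^{-q}$ and $\|c_qw\|\le2e^{-(n-l)q/n}$. Thus the depth is at least $q/n-\log2$ at one of the admissible pairs $(\tau-q,r)$ and $(\tau,r+q)$. Maximality gives $\ell\ge q/n-\log2-\kappa q\ge2\ell-\log2$, which is false. Hence $\dep(g,j)=0$, proving the claim.

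So $\dep(g,k)-\dep(g,j)\ge\ell-O(1)$, and $k-j\asymp\ell$ by \eqref{eqStep}. Rounding $t_k-\tau$ and $r$ to integers changes these depths by $O(1)$ and leaves $O((k-j)^2)$ possibilities for $g$. List the corresponding tests from Lemma~\ref{lDepth}(1). For large $N$, the integer $k$ is caught, with a constant $c$ independent of $m$. Lemma~\ref{lTest} applies.
\end{proof}

Taking $(\tau,r)=(t_k,0)$ shows that no mass escapes.

\subsection{No mass on $\Sing$}
Fix $\eps>0$, a monic irreducible integer polynomial $p$ of degree at least two, and $C_1>0$. Implied constants may depend on $p$ and $C_1$. Let $\mathcal O(\ell_1)$ be the open set of lattices having an endomorphism that is annihilated by $p$, has norm less than $C_1$, and has lower left $1\times d$ block of norm less than $e^{-\ell_1}$. It suffices to show that, for large $\ell_1$, the set of $k$ with $a_{t_k}h(s)\in\mathcal O(\ell_1)$ almost surely has upper density at most $3\eps$.

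We will choose small constants $\eps_1,\eps_2,\kappa$ in this order, then $N$ from Lemma~\ref{lExc}, and finally $\ell_1$. Consider a large $k$ as above that is not $(\kappa,N)$-exceptional. There is an integer matrix
\[
B=\begin{pmatrix}B_1&*\\w&B_2\end{pmatrix},\qquad p(B)=0,
\]
whose conjugate by $a_{t_k}u(s)$ satisfies the stated bounds. The row $w$ is nonzero because $p$ has no integer root. Put $\tau=\max(0,\log\|w\|)$ and $\ell=t_k-\tau\ge\ell_1$.

The matrix $B^\flat=a_\tau u(s)Bu(-s)a_{-\tau}$ is bounded. Its diagonal blocks are $B_1+sw$ and $B_2-ws$, and its upper right block is $O(e^{-\ell})$. Since $p(B^\flat)\mathbf e=0$ and $p$ has simple roots, there is a real root $\beta$ of $p$ with
\begin{equation}\label{eqBeta}
|B_2-ws-\beta|\le\|(B^\flat-\beta)\mathbf e\|\ll e^{-\ell}.
\end{equation}
Put $v=v_k$, $\vartheta=\|(B^\flat-\beta)v\|$, and $g_j=a_{t_j}u(s_j)$. If $j$ is the largest index with $t_j\le t$, then $g_j=a_{O(1)}u(O(1))\,a_tu(s)$.

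\smallskip
\emph{Case 1: $\tau\le\eps_1\ell$.} Take $j=0$ and $\varphi(x)=B_2-wx-\beta$. Then $\|\varphi\|_k\ll e^{-\ell}$ by \eqref{eqBeta}. By (D), $\|\varphi\|_0\gg e^{-\ell/2}$, provided $\eps_1\le1/(2d)$. Since $\|w\|$ and $|B_2-wb|$ are $O(e^{\eps_1t_k})$, the map $\varphi$ lies in an $\F_0$-measurable list of length $O(e^{n\eps_1t_k})$.

\smallskip
\emph{Case 2: $\vartheta\ge e^{-\ell/2}$.} Let $j$ be the largest index with $t_j\le\tau$, and put $\varphi(x)=g_j(B-\beta)u(-x)a_{-t_j}\mathbf e$. Then
\[
\|\varphi(x)\|\asymp\big\|(B^\flat-\beta)\big(\mathbf e+e^\tau(s-x)\big)\big\| .
\]
Thus $\|\varphi\|_k\ll e^{-\ell}$, while \eqref{eqAxis} gives $\|\varphi\|_j\gg e^{-\ell/4}\vartheta\ge e^{-3\ell/4}$. The matrix $g_jBg_j^{-1}$ is a bounded endomorphism of the $\F_j$-measurable lattice $\Lambda=g_j\ZZ^n$. Nonzero endomorphisms of $\Lambda$ have norm $\gg e^{-2\dep\Lambda}$, so there are $O(e^{2n^2\dep\Lambda})$ bounded ones. Since $k$ is not exceptional, $\dep\Lambda\le N+\kappa\ell+O(1)$.

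\smallskip
In both cases $k-j\asymp\ell$ and $\log(\|\varphi\|_j/\|\varphi\|_k)\ge c(k-j)$, with $c$ independent of the constants still to be chosen. Take $\alpha$ from Lemma~\ref{lTest} for this $c$. For each pair $(j,k)$, list the candidates just described in a fixed order, and truncate the list at length $e^{\alpha(k-j)}$. If $\eps_1$ and $\kappa$ are small and $\ell_1$ is large, our $\varphi$ survives the truncation. So Cases 1 and 2 account for upper density at most $\eps$.

\smallskip
\emph{Case 3: $\tau>\eps_1\ell$ and $\vartheta<e^{-\ell/2}$.} Put $\eps_2=\theta\eps_1/(20n)$ and $\tau'=\tau-\eps_2\ell$, and require $\kappa\le\eps_2/3$. Let $j$ be the largest index with $t_j\le\tau'$, and put $\varphi(x)=B_1+xw$. Then $k-j\asymp\ell$ and
\[
\|\varphi\|_k\ll1,\qquad\|\varphi\|_j\ge e^{-t_j}\|w\|\ge e^{\eps_2\ell}.
\]
The matrix $B^*=g_jBg_j^{-1}$ satisfies $\|B^*\|\ll e^{\eps_2\ell}$ and $\|(B^*-\beta)v\|\ll e^{\eps_2\ell}\vartheta$. Hence
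\begin{equation}\label{eqIso}
\|B^*\|\le e^{2\eps_2(t_k-t_j)},\qquad\|(B^*-\beta)v\|\le e^{-(t_k-t_j)/3}.
\end{equation}

We claim that, given $\beta$, no other integer matrix satisfies \eqref{eqIso}. Suppose one does. The difference of the two conjugates is a nonzero endomorphism of $\Lambda=g_j\ZZ^n$. Since $k$ is not exceptional, $\dep\Lambda\le\eps_2\ell$, so the dual lattice is spanned by forms of norm $\ll e^{\eps_2\ell}$. Composing a suitable one with the difference gives a nonzero form $\xi$ in the dual lattice with
\[
\|\xi\|\le e^{5\eps_2\ell},\qquad|\xi(v)|\le e^{-\ell/4}.
\]
Take $r=\theta\eps_1\ell/2=10n\eps_2\ell$, so that $r\le\min(\theta\tau',\ell/4)$. Then $\|\xi c_r^{-1}\|\le2e^{-5\eps_2\ell}$, and the kernel of this form shows that
\[
\dep(a_{\tau'}c_rh(s))\ge5\eps_2\ell-O(1)>N+3\kappa\ell .
\]
So $k$ is exceptional, a contradiction.

The conditions \eqref{eqIso} are $\F_j$-measurable, so $\varphi$ lies in an $\F_j$-measurable list of length at most $n$. A second application of Lemma~\ref{lTest}, with $c\asymp\eps_2$, shows that Case 3 accounts for upper density at most $\eps$. Together with the exceptional integers, the total is at most $3\eps$. \qed

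\section{Proof of Proposition~\ref{pEnt}}\label{sec5}

Let $H$ denote Shannon entropy. For a point $\Theta$ of a Euclidean space, let $[\Theta]_t$ be its cell in the grid of mesh $e^{-t}$. Compact manifolds are taken to be embedded in Euclidean spaces. A bounded random point $\Theta$ is \emph{null} if $H([\Theta]_t)=o(t)$. In estimating this entropy, an event of probability $\eps$ can be discarded at a cost $O(\eps t+1)$.

Let $\G$ be a past. Take a fixed number $l$ of copies of $\omega^+$, conditionally independent given $\G$, and let $\mathbf w_L$ consist of the first $L$ letters of each. Then $H(\mathbf w_L\mid\G)=lLh(\PP)$, while $H(\mathbf w_L)\le lLh(\PP)+o(L)$. So, uniformly over $\G$-measurable $\zeta$ with finitely many values,
\begin{equation}\label{eqMemory}
H(\zeta)\le H(\zeta\mid\mathbf w_L)+o(L).
\end{equation}

Now let $\mu$ be ergodic and adapted, and suppose that $h_\mu(\Phi)=h(\PP)$. Fix a Borel section $X\to\SL_n(\RR)$ that is bounded on compact sets, and let $g$ be its value at $\tilde Z=\rho^{-1}Z$. Thus $W=\rho u(Y)g\ZZ^n$. Put $\hat V=V\oplus\RR\mathbf e$. Let $\Theta$ be the projective class of the linear map $g^{-1}|_{\hat V}$, and let $\xi$ be the projective class of the vector $g^{-1}(\mathbf e-Y)$. For $\eps>0$, let $K\subset X$ be a compact set containing both $W$ and $\tilde Z$ with probability at least $1-\eps$.

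\subsection*{Step 1: $H([\xi]_{\chi L}\mid\omega_0,\dots,\omega_{L-1})=o(L)$}
Let $\delta$ be much smaller than the injectivity radius on $K$. Partition $X$ into $X\setminus K$ and finitely many sets of diameter much smaller than $\delta$. Since $h_\mu(\Phi)=h(\PP)$, the name of $(a^iW)_{0\le i<L}$ for this partition has entropy $o(L)$ given $\omega_0,\dots,\omega_{L-1}$.

Divide the event $W\in K$ into finitely many pieces, on each of which $\rho u(Y)g=p\,u(x)g_*$ with $g_*$ fixed, $p\mathbf e\in\RR\mathbf e$, and $\|p-1\|,\|x\|\le\delta/2$. Then $\xi$ is the class of $g_*^{-1}(\mathbf e-x)$.

Suppose that two points of one piece have $\|x-x'\|\le\delta e^{-\chi(i-1)}$. Their lattices at time $i$ differ by
\[
(a^ipa^{-i})\,u\big(e^{\chi i}(x-x')\big)\,(a^ip'a^{-i})^{-1}=1+O(\delta).
\]
If these lattices lie in the same atom inside $K$, this element is much closer than $\delta$ to the identity. Applying it to $\mathbf e$ then gives $\|x-x'\|\le\delta e^{-\chi i}$. At a time when the name shows $X\setminus K$, we obtain the same bound by subdividing into $O(1)$ parts. The expected number of such times is at most $\eps L$. So, given the name, $[\xi]_{\chi L}$ has entropy $O(\eps L)+O_\eps(1)$. As $\eps$ is arbitrary, Step 1 follows.

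\subsection*{Step 2: $\Theta$ is null}
Take $l=\dim V+2$ conditionally independent futures, giving pairs $(Y_i,\xi_i)$ with $\xi_i=\Theta(\mathbf e-Y_i)$. By (N), the vectors $\mathbf e-Y_i$ almost surely form a projective frame of $\hat V$. So the pairs determine $\Theta$, and outside an event of arbitrarily small probability they do so in a Lipschitz way. The words $\mathbf w_L$ determine each $Y_i$ up to $O(e^{-\chi L})$. By Step 1, $H([\Theta]_{\chi L}\mid\mathbf w_L)=o(L)$. Since $\Theta$ is $\G$-measurable, \eqref{eqMemory} applies.

\subsection*{Step 3: returns}
Fix $C_1>2$. An \emph{$L$-return} of a lattice is an automorphism $\gamma\ne1$ of it with $\|\gamma\|\le e^{2\chi L}$ and the following property: $\gamma$ is within $e^{-(C_1-2)\chi L}$ of a matrix that preserves the flag $V\subset\hat V\subset\RR^n$ and acts on each of $V$, $\hat V/V$, $\RR^n/\hat V$ within $1/(2n)$ of the identity. We claim that, with probability at least $1-\eps-o(1)$, the lattice $W$ lies in $K$ and has an $L$-return.

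Put $\tilde a=R^{-1}a$ and $Y^L=\sum_{i<L}M^i\pi D(\omega_i)$. For $z\in V$ we have $\tilde au(z)\tilde a^{-1}=u(M^{-1}z)$, and therefore
\[
\tilde Z_L:=\tilde Z\circ\Phi^L=\tilde a^Lu(Y^L)\tilde Z .
\]
Define the \emph{type} of a lattice $\tilde Z\in K$ to be $[\Theta]_{C_1\chi L}$ together with the cell of $g$ in a fixed, sufficiently fine grid. By Step 2 there is a set of $e^{o(L)}$ types that contains the type of $\tilde Z_L$ whenever $\tilde Z_L\in K$, except with probability $o(1)$.

For each type in this set choose, when possible, the first word of length $L$ that leads from $\tilde Z$ to a lattice of that type. Let $Y'$ be the corresponding value of $Y^L$. This gives a $\G$-measurable list of $e^{o(L)}$ points. Apply the last assertion of Lemma~\ref{lTest}, with $\F_0=\G$ and $b=0$, to the maps $x\mapsto\pi x-Y'$. It shows that, with probability $1-o(1)$, all the listed points satisfy $\|Y^L-Y'\|\ge e^{-\chi L}$.

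Take the listed point for the type of $\tilde Z_L$, and put $z=M^{-L}(Y^L-Y')$. Then $1\le\|z\|\ll e^{\chi L}$, and $u(-z)\tilde Z_L$ has the same type as $\tilde Z_L$. So $u(-z)\tilde Z_L=q\tilde Z_L$, where $\|q-1\|\le1/(4n)$ and $q|_{\hat V}$ is within $O(e^{-C_1\chi L})$ of a scalar. Hence $u(z)q$ is an $L$-return of $\tilde Z_L$ for large $L$. Conjugating by the bounded element $(\rho u(Y))\circ\Phi^L$ gives an $L$-return of $a^LW$. The claim follows by invariance.

\subsection*{Step 4: a closing argument}
Put $N=(6n^2+1)^{n-1}$, and take $\eps<1/(2N)$ and $C_1>n^2(N+2)$. For large $L$, Step 3 provides a lattice $W$ such that each $a^{iL}W$, $0\le i<N$, lies in $K$ and has an $L$-return. Conjugate these returns to automorphisms $\gamma_i$ of $W$.

A nonempty product of at most $n^2$ of the matrices $\gamma_i-1$ has integer trace. By the choice of $C_1$, it is within $o(1)$ of a matrix that preserves the flag and has trace at most $1/2$ in absolute value. So its trace is zero. These products span the non-unital algebra generated by the $\gamma_i-1$. This algebra therefore consists of nilpotent matrices, and by Engel's theorem it annihilates a nonzero vector. So for every nonempty interval $I$ of indices,
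\[
F_I=\bigcap_{i\in I}\ker(\gamma_i-1)
\]
is a nonzero proper subspace that is rational for $W$.

If $I$ starts at $i$ and has $m$ elements, then $a^{iL}F_I$ is the common kernel of endomorphisms of $a^{iL}W\in K$ of norm $\ll e^{2m\chi L}$. So it has covolume $\ll e^{2nm\chi L}$. Let $I'=I+6n^2m$, and suppose that $F_I=F_{I'}$. For $w\in\bigwedge^l\RR^n$ with $0<l<n$, and $t\geq0$, we have
\begin{equation}\label{eqWeights}
\|w\|\le e^{-t/n}\big(\|a_tw\|+\|a_{-t}w\|\big).
\end{equation}
Hence at the index $i+3n^2m$ this subspace has covolume $\ll e^{-nm\chi L}$. For large $L$ this is impossible in a lattice belonging to $K$. So $F_I\ne F_{I'}$.

By induction, $\dim F_I\le n-1-j$ whenever $I$ has $(6n^2+1)^j$ elements. For $j=n-1$ this contradicts $F_I\ne0$. \qed

\section{Proof of Proposition~\ref{pRigid}}\label{sec6}

Let $\bar\mu$ be the $X$-marginal of $\mu$. It is $a$-invariant and ergodic. For $\bar\mu$-almost every lattice, no nonzero proper rational subspace is $a$-invariant. Indeed, the covolume of such a subspace would tend to zero in one time direction, contradicting Poincar\'e recurrence.

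For a linear form $w$ on $\RR^d$, put $u^-(w)=\left(\begin{smallmatrix}1_d&0\\w&1\end{smallmatrix}\right)$. By \cite[Proposition~7.44]{EL}, the system $(X,\bar\mu,a)$ has a countable generating partition $\mathcal P$ of finite entropy such that, off a null set, points with the same forward name lie on one orbit of the group $\{u^-(w)\}$. The factor $(\omega,\rho)$ has entropy $h(\PP)$. So for $\mathcal A=\sigma(\omega,\rho)\vee\bigvee_{k\ge1}a^{-k}\mathcal P$ we have
\[
H_\mu(\mathcal P\mid\mathcal A)=h_\mu(\Phi)-h(\PP)>0 .
\]
Sampling twice, independently given $\mathcal A$, we obtain points $(\omega,\rho,W)$ and $(\omega,\rho,W')$, both of law $\mu$, such that $W'=u^-(w)W$ and $w\ne0$ with positive probability.

\subsection{Unipotent invariance}
We distinguish two cases.
\begin{itemize}
\item[(I)] If $w|_V\ne0$ with positive probability, let $J=u(\RR^d)$.
\item[(II)] Otherwise let $J=\{1+T:\ T\hat V=0,\ T\RR^n\subset V\}$, where $\hat V=V\oplus\RR\mathbf e$.
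\end{itemize}
In both cases $J$ is a unipotent vector group commuting with $u(V)$. Conjugation by $a$ acts on $J$ as the scalar $e^\chi$ in Case I and trivially in Case II. For $g\in J\setminus\{1\}$ the image of $g-1$ is $a$-invariant, so $J$ acts freely almost everywhere by our first remark.

Let $\mu_p^J$ be the leafwise measures of $\mu$ along $J$, normalized measurably. We use the following standard facts \cite[\S\S6--7]{EL}. On a conull set, $\mu^J_{gp}$ is proportional to the translate of $\mu^J_p$ by $g^{-1}$, and $\mu^J_{\Phi p}$ is proportional to the image of $\mu^J_p$ under conjugation by $a$. Leafwise measures grow subexponentially. If almost all of them are invariant under a fixed subgroup of $J$, then so is $\mu$.

Since $\mu$ is adapted, the law of $W$ given $(\omega,\rho)$ is the translate by $u(\rho Y)$ of the law of $Z$ given $(\omega^-,\rho)$. As $u(\rho Y)$ commutes with $J$, it follows that
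\begin{equation}\label{eqLeaf}
\mu_p^J\ \text{ is almost everywhere a function of }(\omega^-,\rho,Z).
\end{equation}

Fix integers $0\le j\le\ell$. Obtain $\omega'$ from $\omega$ by keeping $(\omega_i)_{i<j}$ and drawing the other letters afresh from their conditional law. Put
\[
z=\rho R^j\big(Y(\sigma^j\omega')-Y(\sigma^j\omega)\big)\in V,
\]
and consider the four points
\begin{align*}
p_1&=\Phi^{2\ell}(\omega,\rho,W),&p_3&=\Phi^{2\ell-j}(\sigma^j\omega',\rho R^j,u(z)a^jW),\\
p_2&=\Phi^{2\ell}(\omega,\rho,W'),&p_4&=\Phi^{2\ell-j}(\sigma^j\omega',\rho R^j,u(z)a^jW').
\end{align*}
The modification at time $j$ leaves $(\omega^-,\rho,Z)$ unchanged. So each $p_i$ has law $\mu$, and by \eqref{eqLeaf}, almost surely,
\begin{equation}\label{eqEqual}
\mu^J_{p_3}=\mu^J_{p_1},\qquad\mu^J_{p_4}=\mu^J_{p_2}.
\end{equation}
Moreover $p_2=u^-(e^{-2\chi\ell}w)p_1$. To compare $p_3$ and $p_4$ we use
\[
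u(z)u^-(w)u(-z)=1+\begin{pmatrix}zw&-w(z)z\\w&-w(z)\end{pmatrix}.
\]

In Case I take $j=\ell$. For bounded $w$ we get $p_4=\big(u(-w(z)z)+o(1)\big)p_3$ as $\ell\to\infty$. Given $(\omega,\rho,W,W')$, the probability that $|w(z)|<\delta\|w|_V\|$ is at most $\eta_{O(\delta)}(\sigma^\ell\omega)$, whose mean tends to zero with $\delta$, uniformly in $\ell$. In Case II keep $j$ fixed. Then $w(z)=0$, so $p_4=\big(1+e^{-\chi j}zw+o(1)\big)p_3$, and $z\ne0$ almost surely by (N).

In both cases, with probability bounded below independently of $\ell$, the form $w$ is bounded and the main term lies in a fixed compact subset of $J\setminus\{1\}$. Inside any conull set, Lusin's theorem gives a compact set of measure close to one on which $p\mapsto\mu_p^J$ is continuous. For each $\ell$ choose an outcome as above with all four points in this compact set, and pass to a convergent subsequence. The points $p_1,p_2$ have the same limit. So by \eqref{eqEqual}, the limits $p$ and $gp$ of $p_3$ and $p_4$ satisfy $\mu_p^J=\mu^J_{gp}$, where $g\in J\setminus\{1\}$.

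Let $\Sigma(p)\subset J$ be the closed group of translations preserving $\mu_p^J$ up to a scalar, and put $\iota(p)=\inf\{\|g-1\|:1\ne g\in\Sigma(p)\}$. In Case I we have shown that $\iota<\infty$ on a set of positive measure, and $\iota\circ\Phi=e^\chi\iota$. In Case II, $\iota$ is invariant and, for each $j$, is $O(e^{-\chi j})$ on a set of positive measure. In both cases $\iota=0$ almost everywhere, by recurrence and ergodicity.

So the identity component of $\Sigma(p)$ is a nonzero subspace of $J$. It is $\Phi$-invariant, hence almost everywhere constant. By subexponential growth it preserves $\mu^J_p$ exactly. Therefore $\bar\mu$ is invariant under a one-parameter unipotent group $J_1$ normalized by $a$.

\subsection{Applying Ratner's theorem}
For a lattice $\Lambda$, let $\mathfrak l_\Lambda$ be the Lie algebra of the smallest algebraic group that contains $J_1$ and is defined over $\QQ$ in the rational structure of $\Lambda$. By Ratner's theorem \cite{Ra}, each $J_1$-ergodic component of $\bar\mu$ is the invariant measure on a closed orbit of a connected group. By \cite[Proposition~3.2]{Shah}, this group has Lie algebra $\mathfrak l_\Lambda$ for typical $\Lambda$. By ergodicity of $\bar\mu$, it now suffices to show that almost every $\Lambda\notin\Sing$ has $\mathfrak l_\Lambda=\mathfrak{sl}_n$.

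We have $\mathfrak l_{a\Lambda}=\operatorname{Ad}(a)\mathfrak l_\Lambda$. By Poincar\'e recurrence in the Grassmannian, $\mathfrak l_\Lambda$ is almost surely fixed by $\operatorname{Ad}(a)$. So its normalizer $\mathfrak j\subset\mathfrak{sl}_n$ is rational for $\Lambda$ and contains the generator of $(a_t)$. By our first remark, $\QQ\Lambda$ is a simple module for $\mathfrak j_\QQ$, and so the commutant is a division algebra. A nonscalar element of it, scaled to preserve $\Lambda$, would put $\Lambda$ in $\Sing$. Thus the commutant is $\QQ$, and by the density theorem $\mathfrak j$ acts irreducibly on $\RR^n$.

Decompose $\mathfrak j=\mathfrak j_-\oplus\mathfrak j_0\oplus\mathfrak j_+$ under $\operatorname{Ad}(a)$. The subspace $\RR\mathbf e+\mathfrak j_+\mathbf e$ is $\mathfrak j$-invariant, so $\mathfrak j_+$ is the whole upper right block. Dually, $\mathfrak j_-$ is the whole lower left block. These blocks generate $\mathfrak{sl}_n$. So $\mathfrak l_\Lambda$ is a nonzero ideal of $\mathfrak{sl}_n$, and hence equals it. \qed

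\section{Proof of Proposition~\ref{pCode}}\label{sec7}

Replace $A$ by a power whose elliptic part, in the real Jordan decomposition, generates a connected compact group. Replace $\nu$ by an ergodic component. The hypothesis on algebraic factors is inherited. It implies that every irreducible factor of the characteristic polynomial of $A$ has a root outside the unit circle, since otherwise some quotient torus would have zero topological entropy.

Write $\RR^d=E\oplus E'$ and $x=x^u+x'$, where $E$ is the unstable subspace of $A$ and $E'$ is its invariant complement. The natural extension of $\nu$ is an ergodic process $(x_k)_{k\in\ZZ}$ with values in $[0,1)^d$. Put
\[
\omega_k=Ax_k-x_{k+1}\in\ZZ^d,\qquad M=A^{-1}|_E,\qquad D(\omega_k)=M\omega_k^u .
\]
Then $y_k=x_k^u$, so $x_0=b+y_0$ with $b=x_0'$. We verify the hypotheses of Theorem~\ref{thm3} with $\F_0=\sigma(\omega^-,b)$.

\subsection{$\F_0$ is a past}
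Let $\mathcal Q$ be the grid in $E'$ of mesh $N^{-d-1}$, and fix $L$. Write $I$ for mutual information. By stationarity,
\[
I\big(\mathcal Q(x'_{-j});\omega_0,\dots,\omega_{L-1}\mid\omega^-\big)
=H\big(\mathcal Q(x_0')\mid(\omega_i)_{i<j}\big)-H\big(\mathcal Q(x_0')\mid(\omega_i)_{i<j+L}\big).
\]
The sum over $0\le j<N$ is $O(L\log N)$, so some term tends to zero as $N\to\infty$. For this $j$, the vector $b-A^jx'_{-j}$ is a function of $\omega^-$, and $\|A^j|_{E'}\|\ll N^d$. Hence $b$ is within $O(1/N)$ of a function of $\omega^-$ and $\mathcal Q(x'_{-j})$. By Pinsker's inequality, letting $N\to\infty$, the vector $b$ is conditionally independent of $\omega_0,\dots,\omega_{L-1}$ given $\omega^-$.

\subsection{Condition (D)}
Let $\xi\ne0$ be an integer form, and let $\xi,\xi A,\dots,\xi A^{l-1}$ be a basis of the invariant space it generates. This space is rational, so $A$ has an expanding eigenvalue on it. Thus the restrictions of these forms to $E'$ are linearly dependent. Expanding their wedge product according to $E\oplus E'$ gives
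\[
1\ll\|\xi\wedge\dots\wedge\xi A^{l-1}\|\ll\|\xi|_E\|\,\|\xi\|^{l-1},
\]
which implies (D).

\subsection{Condition (N)}
Let $r$ be the least integer such that, with positive probability, the law of $y_0$ given $\omega^-$ charges an $r$-dimensional affine subspace. We suppose that $r<\dim E$ and find an algebraic factor of zero entropy.

\smallskip
\emph{The conditional law lies on one subspace.} Let $m_k$ be the largest mass of an $r$-dimensional affine subspace for the law of $y_k$ given $(\omega_i)_{i<k}$. The maximum is attained because distinct such subspaces meet in null sets. Let $\Pi=\Pi(\omega^-)$ attain $m_0$. The martingale $\PP(y_0\in\Pi\mid(\omega_i)_{i<k})$ is at most $m_k$ and has the same mean, so it equals $m_k$. It converges to $0$ or $1$. A convergent stationary ergodic sequence is constant, so $m_k=1$ almost surely.

Thus the conditional law of $y_0$ is carried by $\Pi$ and gives no mass to its proper affine subspaces. Also $\Pi(\omega)=D(\omega_0)+M\Pi(\sigma\omega)$.

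\smallskip
\emph{The direction of $\Pi$ is constant.} Almost surely, $r+1$ conditionally independent copies of $y_0$ span $\Pi$. Their first $L$ letters determine them up to $O(e^{-\chi L/2})$. As in Step 2 of Section~\ref{sec5}, inequality \eqref{eqMemory} shows that $\Pi$ is null.

The direction $S$ of $\Pi$ has an $A$-invariant law. By Poincar\'e recurrence, $S$ is almost surely fixed by the hyperbolic and unipotent parts of $A$. So its law is invariant under the connected compact group generated by the elliptic part. Since $S$ is null, almost all orbits of this group have dimension zero, and so are points. Hence $AS=S$, and $S$ is constant by ergodicity. In particular $y_0$ modulo $S$, being a Lipschitz function of $\Pi$, is null.

\smallskip
\emph{Rational approximations to $S$.} Let $z_L=A^Lx_0-x_L\in\ZZ^d$, and choose $C>0$ with $\|z_L\|\ll e^{CL}$. Since $z_L^u=A^Ly_0-y_L$, we have
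\[
H\big([z_L^u\bmod S]_{dCL}\big)=o(L).
\]
Let $F_L$ be the smallest $A$-invariant subspace containing all differences of values of $z_L$ that give the same cell. It is rational, and
\begin{equation}\label{eqCosets}
z_L\ \text{ lies in one of $e^{o(L)}$ fixed cosets of $F_L$ with probability at least }\tfrac12 .
\end{equation}

The space $F_L+F_{L+1}$ has a basis of integer vectors of norm $\ll e^{CL}$, each within $O(e^{-dCL})$ of $S\oplus E'$. By Cramer's rule, a unit vector in this space has coefficients $\ll e^{(d-1)CL}$, and so is within $o(1)$ of $S\oplus E'$. Therefore
\begin{equation}\label{eqUpper}
\dim\big((F_L+F_{L+1})\cap E\big)\le r\quad\text{for large }L.
\end{equation}

We claim that $\dim(F_L\cap E)=r$ for large $L$. If not, then for infinitely many $L$ there is a unit vector $v\in S$ orthogonal to $F_L\cap E$. Since $y_0=M^L(z_L^u+y_L)$, it follows from \eqref{eqCosets} that, with probability at least $1/2$, the number $\langle y_0,v\rangle$ is within $O(\|M^L\|)$ of one of $e^{o(L)}$ fixed numbers $\beta$.

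On the other hand, the proof of Lemma~\ref{lTest} uses only that $\eta_\delta\to0$. Replace $Q_k$ by
\[
y_0-M^ky_k+M^k\big(\BB\cap\Pi(\sigma^k\omega)\big),
\]
and define $\eta_\delta$ using $\BB\cap\Pi$ in place of $\BB$. Then \eqref{eqStep} and \eqref{eqDecay} hold, and $\eta_\delta\to0$. The last assertion of Lemma~\ref{lTest}, applied to the functions $x\mapsto\langle x,v\rangle-\beta$, shows that the probability above tends to zero. This proves the claim.

\smallskip
\emph{A factor of zero entropy.} By the claim and \eqref{eqUpper}, $A$ has no expanding eigenvalue on the rational subquotient $(F_L+F_{L+1})/F_L$. This subquotient is therefore zero. So $F_{L+1}\subset F_L$ for large $L$, and $F_L$ is eventually a fixed subspace $F$. It is proper because $r<\dim E$.

Consider the points $x_0$ for which $z_L$ lies in a given coset of $F$. In $\RR^d/F$, both $x_0$ and $A^Lx_0$ are confined to sets of bounded diameter. So, for any fixed radius, the images of these points in the torus $\RR^d/(F+\ZZ^d)$ are covered by $L^{O(1)}$ Bowen balls of length $L$. By \eqref{eqCosets}, half of the projected measure is covered by $e^{o(L)}$ Bowen balls. By \cite{BK} this measure has zero entropy, contrary to the hypothesis. Hence $r=\dim E$, which is (N). \qed

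\end{document}
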